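\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\arcosh}{\operatorname{arcosh}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\widehat{\nu}}

\title[Optimal bounds for Poincar\'e constants]{Optimal upper bounds for higher-order Poincar\'e constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 53C23, 58J50}
\keywords{Poincar\'e constant; Eigenvalue ratio; Needle decomposition}

\begin{document}

\begin{abstract}
We determine the best upper bound for the $k$-th modified $p$-Poincar\'e constant of a closed weighted manifold in terms of the measures of $k+1$ subsets and their separation. This sharpens a theorem of Funano and Sakurai for all $k$ and $p$. Under non-negative weighted Ricci curvature we prove a bound which needs fewer subsets and has the optimal order in all its parameters. It corrects an inequality proposed by Funano, which we disprove. Under the same condition we show that $\lambda_k\leq C(k/l)^2\lambda_l$ for $k\geq l\geq1$ with a universal constant $C$, together with the analogue for every $p$. This proves Funano's conjecture on consecutive eigenvalues for closed manifolds and convex domains.
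\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected closed Riemannian manifold, or a bounded convex domain in Euclidean space, of dimension at least two. We fix a probability measure $m=e^{-f}v_g$ on $M$, with $f$ smooth up to the boundary. For $p\in[1,\infty)$ we write $\|\cdot\|$ for the norm of $L^p(m)$. For $k\geq 1$, Funano and Sakurai \cite{FS} introduced the \emph{$k$-th $p$-Poincar\'e constant} and its \emph{modified} version
\[
\nu_{k,p}:=\inf_{L_k}\sup_{\phi\in L_k\setminus\{0\}}\frac{\|\nabla\phi\|^p}{\|\phi-\int\phi\,dm\|^p},\qquad
\hn_{k,p}:=\inf_{L_{k+1}}\sup_{\phi\in L_{k+1}\setminus\{0\}}\frac{\|\nabla\phi\|^p}{\|\phi\|^p}.
\]
Here $L_j$ runs over the $j$-dimensional subspaces of $W^{1,p}(M,m)$, and in the first formula $L_k$ contains no non-zero constant. By Proposition 2.2 in \cite{FS},
\begin{equation}\label{eq:equiv}
\nu_{k,p}\leq\hn_{k,p}\leq2^p\nu_{k,p}.
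\end{equation}
For $p=2$ both equal the $k$-th positive eigenvalue $\lambda_k$ of the weighted Laplacian, with the Neumann condition if $M$ is a domain. The notation $X\lesssim Y$ means $X\leq CY$ for a numerical constant $C$, independent of $p$, of the dimension and of all other data.

\subsection{Closed manifolds}
Let $A_0,\dots,A_k$ be Borel subsets of positive measure, and put
\[
\D(\{A_\alpha\}):=\min_{\alpha\neq\beta}d(A_\alpha,A_\beta),\qquad a_\alpha:=m(A_\alpha),\qquad s:=1-\sum_\alpha a_\alpha.
\]
We always assume $\D(\{A_\alpha\})>0$. The main theorem of \cite{FS} (Theorems 1.1 and 3.4 there) reads
\begin{equation}\label{eq:FS}
\nu_{k,p}^{1/p}\leq\hn_{k,p}^{1/p}\leq\frac{2}{\D(\{A_\alpha\})}\max_\alpha\Big(1+\log\Big(1+\frac{s}{a_\alpha}\Big)\Big).
\end{equation}
Our first result gives the best possible right-hand side. Define
\[
F_p(x):=\int_0^{x^{1/p}}\frac{dt}{(1+t^p)^{1/p}},\qquad
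\Psi_p(a,b,s):=\max_{0\leq\sigma\leq s}\Big\{F_p\Big(\frac\sigma a\Big)+F_p\Big(\frac{s-\sigma}b\Big)\Big\}.
\]

\begin{thm}\label{thm:main}
Let $k\geq1$ and $p\in[1,\infty)$.
\begin{enumerate}
\item For any $(M,m)$ and $\{A_\alpha\}_{\alpha=0}^k$ as above,
\begin{equation}\label{eq:main}
\nu_{k,p}^{1/p}\leq\hn_{k,p}^{1/p}\leq\max_{\alpha\neq\beta}\frac{\Psi_p(a_\alpha,a_\beta,s)}{d(A_\alpha,A_\beta)}.
\end{equation}
\item Fix $n\geq2$ and $0<a_0\leq\dots\leq a_k$ with $s=1-\sum a_\alpha>0$. The supremum of $\D(\{A_\alpha\})\,\hn_{k,p}^{1/p}$ over all closed $n$-dimensional $(M,m)$ and all subsets with $m(A_\alpha)=a_\alpha$ equals $\Psi_p(a_0,a_1,s)$. It is the same if $f$ is required to be constant.
\end{enumerate}
\end{thm}

Thus \eqref{eq:main} is exactly optimal for $\hn_{k,p}$ and for $\lambda_k$. For $\nu_{k,p}^{1/p}$ with $p\neq2$, we determine the optimal bound only within the factor $2$ in \eqref{eq:equiv}.

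\begin{rem}
The integrand in $F_p$ is at most $\min\{1,1/t\}$. Hence
\[
\Psi_p(a,b,s)\leq\min\Big\{2+\frac1p\log^+\frac sa+\frac1p\log^+\frac sb,\ \Big(\frac sa\Big)^{1/p}+\Big(\frac sb\Big)^{1/p}\Big\}.
\]
So \eqref{eq:main} is always strictly stronger than \eqref{eq:FS}. It gains a factor $1/p$ in front of the logarithm, and it tends to zero with $s$.
\end{rem}

\begin{rem}
For $p=2$, bounds of this kind go back to Gromov-Milman \cite{GM} and Chung-Grigor'yan-Yau \cite{CGY}; see also Gozlan-Herry \cite{GH}. In this case $F_2(x)=\operatorname{arsinh}\sqrt x$. For $\sigma+\tau=s$, the Cauchy-Schwarz inequality gives
\[
\cosh\Big(F_2\Big(\frac\sigma a\Big)+F_2\Big(\frac\tau b\Big)\Big)=\frac{\sqrt{(a+\sigma)(b+\tau)}+\sqrt{\tau\sigma}}{\sqrt{ab}}\leq\sqrt{\frac{(a+s)(b+s)}{ab}},
\]
with equality when $\sigma(a+\sigma)=\tau(b+\tau)$. Therefore, if $a_0\leq a_1$ are the two smallest measures, the optimal inequality is
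\begin{equation}\label{eq:p2}
\cosh\big(\D(\{A_\alpha\})\sqrt{\lambda_k}\big)\leq\sqrt{\Big(1+\frac s{a_0}\Big)\Big(1+\frac s{a_1}\Big)}.
\end{equation}
For $k=1$ this is a theorem of Friedman-Tillich \cite{FT}, who showed that it is optimal to first order and also gave a version for $\lambda_k$. Their formula is written with the measures $1-a_0$ and $1-a_1$ of the complements. In \eqref{eq:p2} these become $a_1+s$ and $a_0+s$, which are strictly smaller when $k\geq2$.
\end{rem}

\subsection{Non-negative weighted Ricci curvature}
We next assume
\begin{equation}\label{eq:CD}
\ric_g+\Hess f\geq0.
\end{equation}
For a convex domain this says that $f$ is convex. Funano asked whether, for $k\geq 2$ and $k+1$ subsets of measure at least $\kappa$,
\begin{equation}\label{eq:conj}
\lambda_k^{1/2}\lesssim\frac{1}{\D(\{A_\alpha\})\log k}\log\frac1\kappa
\end{equation}
(see Question 5.1 in \cite{F1} for convex domains, and Remark 6.1 in \cite{FS}). We will see in Subsection \ref{sec:counter} that \eqref{eq:conj} fails on cubes and on flat tori. In the correct statement, $\log k$ is subtracted from $\log(1/\kappa)$, and fewer subsets suffice.

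\begin{thm}\label{thm:curved}
Assume \eqref{eq:CD}. Let $1\leq l\leq k$ and $p\in[1,\infty)$. For any Borel subsets $A_0,\dots,A_l$ of measure at least $\kappa>0$,
\begin{equation}\label{eq:curved}
\nu_{k,p}^{1/p}\leq\hn_{k,p}^{1/p}\lesssim\frac1{\D(\{A_\alpha\})}\Big(\frac kl+\frac1p\log\frac1{(l+1)\kappa}\Big).
\end{equation}
For all $k,l,p$ and $\kappa\leq1/(2l+2)$, the reverse inequality holds, with a numerical constant, for some $(M,m)$ satisfying \eqref{eq:CD} and some such subsets.
\end{thm}

The method also compares the Poincar\'e constants with each other.

\begin{thm}\label{thm:ratio}
Assume \eqref{eq:CD}. For all $1\leq l\leq k$ and $p\in[1,\infty)$,
\[
\hn_{k,p}^{1/p}\lesssim\frac kl\,\hn_{l,p}^{1/p},\qquad \nu_{k,p}^{1/p}\lesssim\frac kl\,\nu_{l,p}^{1/p}.
\]
In particular $\lambda_k\lesssim(k/l)^2\lambda_l$ and $\lambda_{k+1}\lesssim\lambda_k$. The order $k/l$ is optimal.
\end{thm}

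\begin{rem}
For $p=2$, Funano \cite{F2} proved the bound $C^{k-l+1}\log(1/\kappa)/\D(\{A_\alpha\})$ in place of \eqref{eq:curved}. He conjectured $\lambda_{k+1}\lesssim\lambda_k$ (see \cite{F1} and Conjecture 4.1 in \cite{F2}). The paper \cite{F2} allows Alexandrov spaces, which we do not treat. Liu \cite{Liu} proved $\lambda_k\lesssim k^2\lambda_1$, which is the case $l=1$, $p=2$ of Theorem \ref{thm:ratio}. For convex domains in $\R^n$, Funano obtained $\lambda_{k+1}\lesssim n^4\lambda_k$ in \cite{F3} and $\lambda_k\lesssim n^{10}(k/l)^2\lambda_l$ in \cite{F4}. Theorem \ref{thm:ratio} removes the dependence on the dimension.
\end{rem}

We comment on the proofs. As in \cite{GH,FS}, the test functions for Theorem \ref{thm:main} live on disjoint neighborhoods of the $A_\alpha$. We use the extremal profile, and we choose each radius separately. The other two theorems rest on three principles:
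\begin{enumerate}
\item a \emph{sampling principle}, derived from Klartag's needle decomposition \cite{K}, which cuts a whole space of test functions into $j$ pieces at the cost of a factor $j$ (Proposition \ref{prop:sampling} and Lemma \ref{lem:split});
\item a \emph{separation principle}, which is a version of a theorem of E.~Milman \cite{Mi} with constants uniform in $p$ (Lemma \ref{lem:sep});
\item a \emph{shell counting principle} (Lemma \ref{lem:shell}).
\end{enumerate}
The idea of multiplying test functions by functions of one coordinate goes back to Payne-P\'olya-Weinberger \cite{PPW}. Here the coordinate is Klartag's guiding function.

\subsection{Organization}
Section \ref{sec:prelim} collects the tools. In Section \ref{sec:upper} we prove \eqref{eq:main} and its Dirichlet analogue. In Section \ref{sec:curved} we prove the inequalities of Theorems \ref{thm:curved} and \ref{thm:ratio}. Section \ref{sec:sharp} contains all the sharpness assertions and the counterexample to \eqref{eq:conj}.

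\section{Preliminaries}\label{sec:prelim}

\subsection{Modified Poincar\'e constants}
We fix $p$ and abbreviate
\[
\Lambda_k:=\hn_{k,p}^{1/p},\qquad Q(\phi):=\|\nabla\phi\|/\|\phi\|.
\]
By density, it suffices to use subspaces of Lipschitz functions in the definition of $\Lambda_k$. We denote by $U_r(A)$ the open $r$-neighborhood of $A$.

We call Lipschitz functions $\phi_i$ \emph{disjoint} if the sets $\{\phi_i\neq0\}$ are pairwise disjoint. The gradient of a Lipschitz function vanishes almost everywhere on each level set. So both $\|\phi\|^p$ and $\|\nabla\phi\|^p$ are additive over disjoint functions. The definition of $\Lambda_k$ now gives two facts.
\begin{itemize}
\item[(U)] If there are $k+1$ disjoint non-zero functions with $Q\leq\xi$, then $\Lambda_k\leq\xi$.
\item[(L)] If $Q\geq\xi$ on the common kernel of $k$ linear functionals on the space of Lipschitz functions, then $\Lambda_k\geq\xi$.
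\end{itemize}
We will also use that $\|\phi-\int\phi\,dm\|\leq2\|\phi-c\|$ for all $c\in\R$. Hence, by (L), if $\|\phi\|\leq R\|\nabla\phi\|$ for all Lipschitz $\phi$ with median zero, then $\Lambda_1\geq1/(2R)$.

\subsection{Needle decompositions}
The following is Theorems 1.4 and 1.5 in \cite{K}, applied to the nowhere vanishing function $1_B-m(B)$, with the needles normalized to have mass one.

\begin{thm}[\cite{K}]\label{thm:needle}
Assume \eqref{eq:CD}, and let $B$ be a Borel set with $0<m(B)<1$. There are a $1$-Lipschitz function $u:M\to\R$ and a disintegration $m=\int m_x\,d\pi(x)$ over a probability space such that, for almost every $x$:
\begin{enumerate}
\item $m_x$ is the image of a positive log-concave probability density on a bounded open interval under a unit speed geodesic $\gamma_x$ with $u(\gamma_x(t))=t$;
\item $m_x(B)=m(B)$.
\end{enumerate}
\end{thm}

If $\phi$ is Lipschitz, then $|(\phi\circ\gamma_x)'|\leq|\nabla\phi|\circ\gamma_x$ almost everywhere on almost every needle.

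For $T>0$, a \emph{$T$-profile} is a bounded $T$-periodic Borel function $\psi\geq0$ on $\R$ with $\frac1T\int_0^T\psi^p=1$. The constant $1$ is an example.

\begin{lem}\label{lem:1d}
Let $\mu=w\,dt$ be a probability measure with positive log-concave density on a bounded open interval $I$, and let $\mu(B)\geq b>0$. Then there is $t_0\in B$ with $w(t_0)\geq\frac b2\sup w$.

For such $t_0$ and for $T>0$, let $\Sigma(t)$ be the segment of length $\min\{T,|t-t_0|\}$ which starts at $t\in I$ and points towards $t_0$. Put $\mathcal Mg(t):=(\frac1T\int_{\Sigma(t)}|g|^p)^{1/p}$. Then for every $T$-profile $\psi$,
\begin{equation}\label{eq:max}
\|\psi\,\mathcal Mg\|_{L^p(\mu)}\leq(2/b)^{1/p}\|g\|_{L^p(\mu)}.
\end{equation}
\end{lem}

\begin{proof}
Extend $w$ by zero. Choose $t_*$ with $w(t_*)\geq\frac34\sup w$, and put $\delta:=2b/3$. Suppose that $t_1>t_*$ and $w(t_1)\leq\delta w(t_*)$. Log-concavity gives $w(t_1+y)\leq\delta w(t_*+y)$ for $y\geq0$, so $\mu(t>t_1)\leq\delta\mu(t>t_*)$. The same holds to the left of $t_*$. Thus $\mu(w\leq\delta w(t_*))\leq\delta<b$, and $t_0$ exists.

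For $t'\in\Sigma(t)$ we have $w(t')\geq\min\{w(t),w(t_0)\}\geq\frac b2w(t)$. For fixed $t'\neq t_0$, the set of $t$ with $t'\in\Sigma(t)$ lies in an interval of length $T$. Hence \eqref{eq:max} follows from Fubini's theorem.
\end{proof}

By H\"older's inequality, a Lipschitz function $\phi$ on $I$ satisfies
\begin{equation}\label{eq:osc}
|\phi(t)|\leq|\phi(t')|+T\,\mathcal M(\phi')(t)\qquad(t'\in\Sigma(t)).
\end{equation}

\section{Upper bounds for Poincar\'e constants}\label{sec:upper}

\subsection{The extremal profile}
Let $S:[0,\infty)\to[0,\infty)$ be the generalized hyperbolic sine, that is, the inverse of $y\mapsto\int_0^y(1+t^p)^{-1/p}dt$. It satisfies
\begin{equation}\label{eq:S}
S(0)=0,\qquad(S')^p=1+S^p,\qquad S(F_p(x))^p=x.
\end{equation}

\begin{lem}\label{lem:test}
Let $m(A)=a>0$ and $r,\xi>0$, and put $\sigma:=m(U_r(A)\setminus A)$. If $\xi r\geq F_p(\sigma/a)$, then $\phi:=S(\xi(r-d(\cdot,A))_+)$ satisfies $Q(\phi)\leq\xi$.
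\end{lem}

\begin{proof}
The gradient of $\phi$ vanishes almost everywhere outside $U_r(A)\setminus A$. On this set $|\nabla\phi|^p\leq\xi^p(1+\phi^p)$. Since $\int_A\phi^p\,dm=aS(\xi r)^p\geq\sigma$, we obtain
\[
\|\nabla\phi\|^p\leq\xi^p\Big(\sigma+\int_{U_r(A)\setminus A}\phi^p\,dm\Big)\leq\xi^p\|\phi\|^p.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (1)}
Fix $0<\xi<\Lambda_k$. Put $\sigma_\alpha(r):=m(U_r(A_\alpha)\setminus A_\alpha)$, with $\sigma_\alpha(0)=0$, and
\[
\rho_\alpha:=\inf\{r>0\mid\xi r\geq F_p(\sigma_\alpha(r)/a_\alpha)\}<\infty,\qquad
\theta:=\min_{\alpha\neq\beta}\frac{d(A_\alpha,A_\beta)}{\rho_\alpha+\rho_\beta}\in(0,\infty].
\]
If $\theta>1$, then Lemma \ref{lem:test} provides $k+1$ disjoint functions with $Q\leq\xi$. This contradicts (U). Hence $\theta\leq1$.

Let $\alpha,\beta$ attain the minimum. Take $0<\theta'<\theta$ and put $r_\gamma:=\theta'\rho_\gamma$. The sets $A_\gamma\cup U_{r_\gamma}(A_\gamma)$ are pairwise disjoint, so $\sigma_\alpha(r_\alpha)+\sigma_\beta(r_\beta)\leq s$. For each $\gamma$, either $r_\gamma=0$ or $r_\gamma<\rho_\gamma$. In both cases $\xi r_\gamma\leq F_p(\sigma_\gamma(r_\gamma)/a_\gamma)$. Therefore
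\[
\xi\theta'(\rho_\alpha+\rho_\beta)\leq\Psi_p(a_\alpha,a_\beta,s).
\]
Letting $\theta'\to\theta$ gives $\xi\,d(A_\alpha,A_\beta)\leq\Psi_p(a_\alpha,a_\beta,s)$. Since $\xi<\Lambda_k$ was arbitrary, \eqref{eq:main} follows. \qed

\begin{rem}
Let $M$ be a compact manifold with boundary. Let $A_1,\dots,A_k$ have positive measures $a_\alpha$, and positive distances from each other and from $\partial M$. Put $s=1-\sum a_\alpha$. The Dirichlet constant $\nu^D_{k,p}$ of \cite{FS}, defined by the $k$-dimensional subspaces of $W^{1,p}_0$, satisfies
\[
(\nu^D_{k,p})^{1/p}\leq\max\Big\{\max_{\alpha\neq\beta}\frac{\Psi_p(a_\alpha,a_\beta,s)}{d(A_\alpha,A_\beta)},\ \max_\alpha\frac{F_p(s/a_\alpha)}{d(A_\alpha,\partial M)}\Big\}.
\]
To see this, repeat the proof with the additional set $A_0:=\partial M$, which is given the radius $\rho_0:=0$ and no test function. This improves Theorem 1.2 in \cite{FS}.
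\end{rem}

\section{Upper bounds under non-negative curvature}\label{sec:curved}
In this section we assume \eqref{eq:CD}. We set $b_p:=2^{-p-9}$ and $K:=2^{11}$, so that $(2/b_p)^{1/p}\leq K$.

\subsection{Key principles}
We begin with the sampling principle. It is essential that one function $u$ serves for all $\phi$.

\begin{prop}\label{prop:sampling}
Let $b_p\leq m(B)<1$, and let $u$ be given by Theorem \ref{thm:needle}. For all $T>0$, all $T$-profiles $\psi,\eta$, and all Lipschitz functions $\phi$ vanishing on $B$,
\begin{equation}\label{eq:sampling}
\|\eta(u)\phi\|\leq K\big(\|\psi(u)\phi\|+T\|\nabla\phi\|\big).
\end{equation}
\end{prop}

\begin{proof}
Restrict $\phi$ to a needle, parametrized by $t=u$, and take $t_0$ from Lemma \ref{lem:1d}. Then $\phi(t_0)=0$. The segment $\Sigma(t)$ either contains $t_0$ or is a full period of $\psi$. In both cases $\min_{\Sigma(t)}|\phi|\leq\mathcal M(\psi\phi)(t)$. By \eqref{eq:osc},
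\[
|\phi|\leq\mathcal M(\psi\phi)+T\mathcal M(\phi').
\]
Multiplying by $\eta$ and using \eqref{eq:max}, we get \eqref{eq:sampling} with $m_x$ in place of $m$. We conclude by taking the $L^p(\pi)$-norm of both sides.
\end{proof}

For an integer $j\geq1$ and $1\leq i\leq j$, let $\psi_i$ be the $T$-periodic function which on $[0,T]$ is the symmetric tent over $[(i-1)T/j,iT/j]$ of height $(j(p+1))^{1/p}$. It is a $T$-profile, and its height is at most $2j^{1/p}$.

\begin{lem}\label{lem:split}
Let $B,u,\phi$ be as in Proposition \ref{prop:sampling}. The functions $\psi_i(u)\phi$, $i=1,\dots,j$, are disjoint, and
\begin{align}
\|\phi\|&\leq K\|\psi_i(u)\phi\|+KT\|\nabla\phi\|,\label{eq:a}\\
\|\nabla(\psi_i(u)\phi)\|&\leq\frac{6Kj}T\big(\|\phi\|+T\|\nabla\phi\|\big).\label{eq:b}
\end{align}
In particular, if $\phi\neq0$, $Q(\phi)\leq\xi$ and $T=1/(2K\xi)$, then they are non-zero and satisfy $Q\lesssim j\xi$.
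\end{lem}

\begin{proof}
The inequality \eqref{eq:a} is \eqref{eq:sampling} with $\eta=1$. The function $\eta_i:=j^{1/p}1_{\operatorname{supp}\psi_i}$ is a $T$-profile, and
\[
|\nabla(\psi_i(u)\phi)|\leq2j|\nabla\phi|+\frac{4j}T\eta_i(u)|\phi|
\]
almost everywhere. So \eqref{eq:b} follows from \eqref{eq:sampling} with $\eta=\eta_i$ and $\psi=1$. The last assertion follows from \eqref{eq:a} and \eqref{eq:b}.
\end{proof}

We turn to the separation principle. For fixed $p$, with constants depending on $p$, it follows from the work of E.~Milman \cite{Mi}. The use of needles for such statements is due to Klartag \cite{K}.

\begin{lem}\label{lem:sep}
We have $\Lambda_1>0$, and there are Borel sets $B_1,B_2$ of measure at least $b_p$ with $d(B_1,B_2)\gtrsim1/\Lambda_1$.
\end{lem}

\begin{proof}
Let $R\in(0,\infty)$ be the supremum of $d(B_1,B_2)$ over all pairs of sets of measure at least $b_p$. It suffices to show $\Lambda_1\gtrsim1/R$.

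We first prove that every Lipschitz function $\phi\geq0$ with $m(\phi=0)\geq1/2$ satisfies
\begin{equation}\label{eq:weak}
m(\phi\geq1)\leq6(64R)^p\|\nabla\phi\|^p.
\end{equation}
We may assume that the left-hand side is positive. Apply Theorem \ref{thm:needle} to the set $\{\phi\geq1\}$. Let $J$ be the closed interval between the lower and upper $b_p$-quantiles of $u$. Then $m(u\notin J)\leq2b_p$, and $J$ has length at most $R$ because $u$ is $1$-Lipschitz. By Markov's inequality, the needles with $m_x(\phi=0)\geq1/4$ have $\pi$-measure at least $1/3$, and those with $m_x(u\notin J)>12b_p$ have $\pi$-measure at most $1/6$. Thus the needles with
\[
m_x(\phi=0)\geq1/4,\qquad m_x(u\notin J)\leq12b_p
\]
have $\pi$-measure at least $1/6$.

Consider such a needle, with density $w$ extended by zero. Lemma \ref{lem:1d} with $b=1/8$ gives $t_0\in J$ with $\phi(t_0)=0$ and $w(t_0)\geq\frac1{16}\sup w\geq1/(32R)$. The interval $(t_0+R,t_0+2R)$ misses $J$. Hence
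\[
\min\{w(t_0),w(t_0+2R)\}\leq12b_p/R\leq384\,b_p\,w(t_0)<2^{-p}w(t_0).
\]
By log-concavity, $w(t+2R)\leq2^{-p}w(t)$ for all $t\geq t_0$. The symmetric inequality holds for $t\leq t_0$.

Take $T=2R$, and let $t^*$ be the other endpoint of $\Sigma(t)$. Since $\phi(t_0)=0$, the last two inequalities show that $t\mapsto\phi(t^*)$ has $L^p(w\,dt)$-norm at most half that of $\phi$. So \eqref{eq:osc} and \eqref{eq:max} give $\|\phi\|_{L^p(m_x)}\leq64R\|\nabla\phi\|_{L^p(m_x)}$. In particular,
\[
m(\phi\geq1)=m_x(\phi\geq1)\leq(64R)^p\int|\nabla\phi|^p\,dm_x.
\]
Integrating over these needles proves \eqref{eq:weak}.

We now use Maz'ya's truncation argument. Applying \eqref{eq:weak} to $\min\{1,(2^{-i}\phi-1)_+\}$ for $i\in\mathbb Z$, we find
\[
\|\phi\|^p\leq\sum_i2^{(i+2)p}m(\phi\geq2^{i+1})\leq6(256R)^p\sum_i\int_{\{2^i<\phi<2^{i+1}\}}|\nabla\phi|^p\,dm.
\]
Thus $\|\phi\|\lesssim R\|\nabla\phi\|$. This applies to the positive and negative parts of any Lipschitz function with median zero. Hence $\Lambda_1\gtrsim1/R$.
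\end{proof}

The shell counting principle does not use the curvature condition.

\begin{lem}\label{lem:shell}
Let $m(A)>0$, $r>0$ and $U_r(A)\neq M$. Let $L\geq1$ be an integer with $m(U_r(A))\leq2^{pL}m(A)$. Then for some $1\leq q\leq20L$ there are $q$ disjoint non-zero functions which vanish outside $U_r(A)$ and satisfy $Q\leq60q/r$.
\end{lem}

\begin{proof}
Put $N:=20L$, $\delta:=r/N$ and $\rho:=d(\cdot,A)$. The shells $Y_i:=\{(i-1)\delta\leq\rho<i\delta\}$, $1\leq i\leq N$, have positive measure since $M$ is connected. Define the integers $z_i:=\lfloor\frac1p\log_2m(Y_i)\rfloor$. As $A\subset Y_1$, we have $z_i\leq z_1+L$.

Suppose first that $z_i\leq z_1-L$ for some $i$. Consider the function of $\rho$ which equals $1$ up to $(i-1)\delta$, decreases linearly to $0$ at $i\delta$, and vanishes afterwards. It has $Q\leq2^{1-L}/\delta\leq20/r$, so we can take $q=1$. We may therefore assume that the $z_i$ take at most $2L$ values.

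For $1\leq i<i'\leq N$ with $i'-i\geq2$, define the \emph{height}
\[
h(i,i'):=\max_{i<j<i'}z_j-\max\{z_i,z_{i'}\}.
\]
Let $\phi_{i,i'}$ be the continuous function of $\rho$ which equals $1$ on $[i\delta,(i'-1)\delta]$, vanishes outside $((i-\frac12)\delta,(i'-\frac12)\delta)$, and is linear on the two remaining intervals. Its gradient is at most $2/\delta$ and is carried by $Y_i\cup Y_{i'}$. Hence
\begin{equation}\label{eq:height}
Q(\phi_{i,i'})\leq8\cdot2^{-h(i,i')}/\delta=160L\,2^{-h(i,i')}/r.
\end{equation}
Disjoint open intervals $(i,i')$ give disjoint functions.

There are at least $18L$ indices $1<i<N$, and each satisfies one of
\[
\text{(a) }z_i\geq\max\{z_{i-1},z_{i+1}\},\qquad\text{(b) }z_{i+1}>z_i,\qquad\text{(c) }z_{i-1}>z_i.
\]
So one of the three conditions holds for at least $6L$ indices. If it is (a), we select $q=3L$ of them with the same parity. The intervals $(i-1,i+1)$ are disjoint and have non-negative height, so \eqref{eq:height} gives the claim.

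Suppose it is (b). The indices $i$ with $z_j>z_i$ for all $j>i$ have distinct values $z_i$, so there are at most $2L$ of them. Thus for at least $4L$ indices $i$ of type (b) there is a first $i'>i$ with $z_{i'}\leq z_i$. Then $i'\geq i+2$ and $h(i,i')\geq1$.

If $i<i_1<i'$ for two such indices $i$ and $i_1$, then $z_{i_1}>z_i\geq z_{i'}$. This gives $i_1'\leq i'$ and $h(i_1,i_1')<h(i,i')$. Consequently, intervals of the same height are disjoint. Since $\sum_{h\geq1}2^{-h}=1$, some height $h\geq1$ occurs $q\geq4L\,2^{-h}$ times. By \eqref{eq:height}, the corresponding functions have $Q\leq40q/r$. Case (c) follows in the same way, with the order of the indices reversed.
\end{proof}

\subsection{Proof of the inequality in Theorem \ref{thm:curved}}
Put $r:=\D(\{A_\alpha\})/2$. The $l+1$ sets $\Omega_\alpha:=U_r(A_\alpha)$ are pairwise disjoint. We keep the $l':=\lceil l/2\rceil$ of them with the smallest measures. Each of these satisfies
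\[
m(\Omega_\alpha)\leq\frac1{l+2-l'}\leq\frac2{l+3}\leq\frac12.
\]
So Lemma \ref{lem:shell} applies with $L:=\lceil\frac1p\log_2\frac2{(l+1)\kappa}\rceil\geq1$. It gives $q_\alpha\leq20L$ disjoint functions which vanish outside $\Omega_\alpha$ and have $Q\leq60q_\alpha/r$.

Put $k':=\lceil(k+1)/l'\rceil\lesssim k/l$. By Lemma \ref{lem:split} with $B=M\setminus\Omega_\alpha$, we cut each of these functions into $\lceil k'/q_\alpha\rceil$ disjoint non-zero pieces. Each piece satisfies
\[
Q\lesssim\Big\lceil\frac{k'}{q_\alpha}\Big\rceil\frac{q_\alpha}r\leq\frac{k'+20L}r\lesssim\frac1r\Big(\frac kl+\frac1p\log\frac1{(l+1)\kappa}\Big).
\]
In total there are at least $l'k'\geq k+1$ disjoint pieces. Now (U) gives \eqref{eq:curved}. \qed

\subsection{Proof of the inequalities in Theorem \ref{thm:ratio}}
Fix $\xi>\Lambda_l$ and an $(l+1)$-dimensional space $E$ of Lipschitz functions with $Q\leq\xi$. For each integer $j\geq1$ we will construct a space of dimension $j(l+1)$ with $Q\lesssim j\xi$.

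\emph{Step 1: localization.}
Take $B_1,B_2$ from Lemma \ref{lem:sep}. Since $\xi>\Lambda_1$, we have $d(B_1,B_2)\gtrsim1/\xi$. Define
\[
v:=\min\Big\{1,\frac{d(\cdot,B_1)}{d(B_1,B_2)}\Big\},\quad\chi:=\min\{1,2v\},\quad\chi_1:=(2v-1)_+,\quad\chi_2:=1-\chi_1.
\]
These functions take values in $[0,1]$ and have Lipschitz constants $\lesssim\xi$. Moreover, $\chi$ and $\chi_1$ vanish on $B_1$, $\chi_2$ vanishes on $B_2$, and $\chi\chi_1=\chi_1$. There is a numerical constant $C_1$ with $\|\nabla(\chi_\alpha\phi)\|\leq C_1\xi\|\phi\|$ for $\phi\in E$ and $\alpha=1,2$.

\emph{Step 2: splitting.}
Let $u_\alpha$ be the function which Theorem \ref{thm:needle} associates with $B_\alpha$. Take the tents $\psi_1,\dots,\psi_j$ of period $T:=1/(4KC_1\xi)$. For $\phi\in E$, we apply \eqref{eq:a} to $\chi_1\phi$ and to $\chi_2\phi$, add the results, and absorb the gradient terms. Together with \eqref{eq:b}, this gives
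\[
\|\phi\|\leq2K\sum_{\alpha=1}^2\|\psi_i(u_\alpha)\chi_\alpha\phi\|,\qquad\|\nabla(\psi_i(u_\alpha)\chi_\alpha\phi)\|\lesssim j\xi\|\phi\|.
\]
For $(\phi_1,\dots,\phi_j)\in E^j$ put
\[
G_\alpha:=\sum_{i=1}^j\psi_i(u_\alpha)\chi_\alpha\phi_i,\qquad Z:=\|G_1\|+\|G_2\|.
\]
The summands of each $G_\alpha$ are disjoint. Hence, by Minkowski's inequality,
\begin{equation}\label{eq:Z}
\Big(\sum_i\|\phi_i\|^p\Big)^{1/p}\leq2KZ,\qquad\|\nabla G_\alpha\|\lesssim j\xi Z.
\end{equation}

\emph{Step 3: gluing.}
The functions $G_1$ and $G_2$ might cancel in their sum. We prevent this by an oscillating factor. For $e\in\{0,1\}$ let $g_e:=\chi(eG_1+G_2)$. These functions vanish on $B_1$, and $g_1-g_0=G_1$. By \eqref{eq:Z}, $\|\nabla g_e\|\leq C_2j\xi Z$ for a numerical constant $C_2$.

Put $T':=1/(8KC_2j\xi)$. Let $\vartheta:\R\to[0,1]$ be $T'$-periodic and $(4/T')$-Lipschitz, and let it take each of the values $0$ and $1$ on exactly a quarter of a period. Define
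\[
H:=\vartheta(u_1)G_1+G_2.
\]
On $\{\vartheta(u_1)=e\}$ we have $|g_e|\leq|H|$. Proposition \ref{prop:sampling}, with the $T'$-profiles $\eta=1$ and $\psi=4^{1/p}1_{\{\vartheta=e\}}$, therefore gives
\[
\|g_e\|\leq4K\|H\|+Z/8.
\]
It follows that
\[
Z\leq\|H\|+2\|G_1\|\leq(1+16K)\|H\|+Z/2,
\]
so $Z\lesssim\|H\|$. By \eqref{eq:Z}, the linear map $(\phi_1,\dots,\phi_j)\mapsto H$ is injective, and
\[
\|\nabla H\|\leq\frac4{T'}\|G_1\|+\|\nabla G_1\|+\|\nabla G_2\|\lesssim j\xi Z\lesssim j\xi\|H\|.
\]
Its image is the required space.

Taking $j=\lceil(k+1)/(l+1)\rceil\leq2k/l$ and letting $\xi\to\Lambda_l$, we obtain $\Lambda_k\lesssim(k/l)\Lambda_l$. The inequality for $\nu_{k,p}$ follows from \eqref{eq:equiv}. \qed

\section{Sharpness}\label{sec:sharp}

\subsection{Sharpness of Theorem \ref{thm:main}}
We first show that Lemma \ref{lem:test} is an equality for a weighted interval with an atom at one end.

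\begin{lem}\label{lem:model}
Let $a>0$, $\sigma\geq0$ and $r:=F_p(\sigma/a)$. Put $c:=aS(r)^{p-1}S'(r)$ and $w:=c\,(S')^{-p}$. Then $\int_0^rw=\sigma$, and every Lipschitz function $\phi$ with $\phi(0)=0$ satisfies
\[
\int_0^r|\phi|^pw+a|\phi(r)|^p\leq\int_0^r|\phi'|^pw.
\]
\end{lem}

\begin{proof}
We may assume $\sigma>0$. By \eqref{eq:S}, $S''=S^{p-1}(S')^{2-p}$. Thus $(S/S')'=(S')^{-p}$, and $\int_0^rw=aS(r)^p=\sigma$. The function $V:=w(S'/S)^{p-1}=c/(S'S^{p-1})$ satisfies
\[
V(r)=a,\qquad V'=-w-(p-1)w(S'/S)^p.
\]
By Young's inequality, $(V|\phi|^p)'\leq w|\phi'|^p-w|\phi|^p$. Since $V|\phi|^p=O(t)$ as $t\to0$, integration proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
The function $\Psi_p$ is non-increasing in its first two arguments and symmetric in them. So the upper bound follows from (1). For the lower bound, choose $\sigma_0+\sigma_1=s$ attaining $D:=\Psi_p(a_0,a_1,s)$. Let $r_i,w_i$ be given by Lemma \ref{lem:model} for $(a_i,\sigma_i)$, so that $r_0+r_1=D$.

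On the circle $\Gamma=\R/(k+1)D\mathbb Z$ consider the points $x_\alpha:=-r_0+\alpha D$, $0\leq\alpha\leq k$. Let $w(t)$ be $w_0(-t)$ on $[x_0,0)$, $w_1(t)$ on $(0,x_1]$, and zero elsewhere. For large $N$, let $\omega_\alpha$ be the probability density on $\Gamma$ proportional to $e^{-Nd(\cdot,x_\alpha)}$. Then $W:=w+\sum_\alpha a_\alpha\omega_\alpha$ is a probability density.

Integration by parts on the two half circles issuing from $x_\alpha$, followed by H\"older's inequality, gives
\[
\|\phi-\phi(x_\alpha)\|_{L^p(\omega_\alpha)}\leq\frac pN\|\phi'\|_{L^p(\omega_\alpha)}.
\]
Suppose that $\phi$ vanishes at the $k$ points $0,x_2,\dots,x_k$. By Minkowski's inequality and Lemma \ref{lem:model},
\begin{align*}
\|\phi\|_{L^p(W)}&\leq\Big(\int|\phi|^pw+\sum_\alpha a_\alpha|\phi(x_\alpha)|^p\Big)^{1/p}+\frac pN\|\phi'\|_{L^p(W)}\\
&\leq\Big(1+\frac pN\Big)\|\phi'\|_{L^p(W)}.
\end{align*}
The density $W$ is piecewise continuous and bounded away from zero. In particular $\sup|\phi|\leq C(W)\|\phi'\|_{L^p(W)}$ for such $\phi$. Take a smooth majorant of $W$ which is sufficiently close to it in $L^1$, and normalize it. We get a smooth probability density $\widetilde W\geq(1-1/N)W$ such that $\|\phi\|_{L^p(\widetilde W)}\leq(1+2p/N)\|\phi'\|_{L^p(\widetilde W)}$ for these $\phi$.

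Now let $M:=\Gamma\times\mathbb S^{n-1}$ carry the metric $dt^2+\delta^2\widetilde W(t)^{2/(n-1)}g_{\mathbb S^{n-1}}$. Its normalized volume measure $m$ is the product of $\widetilde W\,dt$ and the uniform measure. For a Lipschitz function $\phi$ on $M$, let $\bar\phi(t)$ be its average over the fiber. Then $\|\bar\phi'\|\leq\|\nabla\phi\|$. The Poincar\'e inequality on the sphere gives $\|\phi-\bar\phi\|\leq C\delta\|\nabla\phi\|$ with $C$ independent of $\delta$. We impose the $k$ conditions $\bar\phi(0)=\bar\phi(x_2)=\dots=\bar\phi(x_k)=0$. For small $\delta$, (L) yields $\Lambda_k\geq(1+3p/N)^{-1}$.

The sets $\{d(t,x_\alpha)\leq N^{-1/2}\}\subset M$ have mutual distances at least $D-2N^{-1/2}$. Their measures are at least $a_\alpha-o(1)$ as $N\to\infty$. To obtain the exact measures, we run the construction with $(1+\epsilon)a_\alpha$ in place of $a_\alpha$ and pass to subsets of measure $a_\alpha$. Letting $N\to\infty$ and then $\epsilon\to0$, we conclude by the continuity of $\Psi_p$.
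\end{proof}

\subsection{Sharpness of Theorems \ref{thm:curved} and \ref{thm:ratio}}
Let $M=(0,1)\times(0,1/k)$ with the uniform measure. It is made of $k$ squares of side $1/k$. If $\phi$ has mean zero on each square, then averaging in one variable at a time gives $\|\phi\|\leq(2/k)\|\nabla\phi\|$. So $\Lambda_k\geq k/2$ by (L). On the other hand, $l+1$ disjoint tents in the first variable give $\Lambda_l\leq4(l+1)$. Hence the order $k/l$ in Theorem \ref{thm:ratio} is optimal.

The same rectangle contains $l+1$ strips of measure $1/(2l+2)$ separated by gaps of width $1/(2l)$. For these, $\D(\{A_\alpha\})\Lambda_k\geq k/(4l)$.

It remains to realize the second term in \eqref{eq:curved}. We may assume $L:=\log\frac1{(l+1)\kappa}\geq4$, since otherwise it is $\lesssim k/l$. Put $n:=l+1$, and let $M=(0,T)^n$ with density proportional to $e^{-\sum_\alpha x_\alpha}$. Each factor has Cheeger constant at least $1$. By Bobkov-Houdr\'e \cite{BH}, the Cheeger constant of a power of a probability measure on $\R$ is at least $1/(2\sqrt6)$ times that of the measure. Applying the Cheeger inequality to $(\phi_\pm)^p$, where $\phi$ has median zero, we get $\|\phi\|\leq2\sqrt6\,p\|\nabla\phi\|$. Thus $\Lambda_k\geq\Lambda_1\gtrsim1/p$.

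With $t:=\log(2n)$, define
\[
A_\alpha:=\{x_\alpha>t+L-2,\ x_\beta<t\text{ for all }\beta\neq\alpha\}\qquad(0\leq\alpha\leq l).
\]
As $T\to\infty$, the measure of $A_\alpha$ tends to $\frac{e^{2-L}}{2n}(1-\frac1{2n})^{n-1}\geq\frac{e^2}4\kappa>\kappa$. Moreover, $\D(\{A_\alpha\})\geq L-2\geq L/2$. Hence $\D(\{A_\alpha\})\Lambda_k\gtrsim L/p$ for large $T$. One of the two examples attains the right-hand side of \eqref{eq:curved} up to a numerical constant. By \eqref{eq:equiv} the same is true for $\nu_{k,p}$. This completes the proofs of Theorems \ref{thm:curved} and \ref{thm:ratio}.

\subsection{Note on the inequality \eqref{eq:conj}}\label{sec:counter}
Let $M$ be the cube $(0,4)^n$ or the flat torus $(\R/4\mathbb Z)^n$, with the uniform measure. Then $\lambda_k\geq\lambda_1\geq\pi^2/16$.

By Hoeffding's inequality, a Hamming ball of radius $n/4$ in $\{0,1\}^n$ has at most $2^ne^{-n/8}$ points. The standard greedy choice therefore gives $k+1\geq e^{n/8}$ words with mutual Hamming distances greater than $n/4$. To a word $y$ we attach the box $\prod_i(2y_i,2y_i+1)$. These boxes have measure $\kappa=4^{-n}$ and mutual distances at least $\sqrt n/2$. The right-hand side of \eqref{eq:conj} is thus $O(n^{-1/2})$, and \eqref{eq:conj} is false.

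By Theorem \ref{thm:curved}, the inequality \eqref{eq:conj} does hold under \eqref{eq:CD} when $\kappa\gtrsim1/k$. Without \eqref{eq:CD} it fails even in this range. Indeed, for $a_\alpha=1/(2k+2)$, Theorem \ref{thm:main} shows that the supremum of $\D(\{A_\alpha\})\sqrt{\lambda_k}$ is $\arcosh(k+2)$.

\begin{thebibliography}{99}
\bibitem{BH} S.~G. Bobkov and C. Houdr\'e, \emph{Isoperimetric constants for product probability measures}, Ann. Probab. 25 (1997), 184--205.
\bibitem{CGY} F.~R.~K. Chung, A. Grigor'yan and S.-T. Yau, \emph{Upper bounds for eigenvalues of the discrete and continuous Laplace operators}, Adv. Math. 117 (1996), 165--178.
\bibitem{FT} J. Friedman and J.-P. Tillich, \emph{Laplacian eigenvalues and distances between subsets of a manifold}, J. Differential Geom. 56 (2000), 285--299.
\bibitem{F1} K. Funano, \emph{Applications of the `ham sandwich theorem' to eigenvalues of the Laplacian}, arXiv:1609.05549.
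\bibitem{F2} K. Funano, \emph{Estimates of eigenvalues of Laplacian by a reduced number of subsets}, arXiv:1601.07581.
\bibitem{F3} K. Funano, \emph{A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space}, arXiv:2305.04398.
\bibitem{F4} K. Funano, \emph{A note on the distribution of Neumann eigenvalues of the Laplacian on a Euclidean convex domain}, arXiv:2603.16135.
\bibitem{FS} K. Funano and Y. Sakurai, \emph{Upper bounds for higher-order Poincar\'e constants}, arXiv:1907.03617.
\bibitem{GH} N. Gozlan and R. Herry, \emph{Multiple sets exponential concentration and higher order eigenvalues}, Potential Anal. (2020); arXiv:1804.06133.
\bibitem{GM} M. Gromov and V.~D. Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983), 843--854.
\bibitem{K} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. 249 (2017); arXiv:1408.6322.
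\bibitem{Liu} S. Liu, \emph{An optimal dimension-free upper bound for eigenvalue ratios}, arXiv:1405.2213.
\bibitem{Mi} E. Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. 177 (2009), 1--43.
\bibitem{PPW} L.~E. Payne, G. P\'olya and H.~F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956), 289--298.
\end{thebibliography}

\end{document}
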